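\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\acl{\operatorname{acl}}
\def\tp{\operatorname{tp}}
\def\vol{\operatorname{vol}}
\def\ord{\operatorname{ord}}
\def\rank{\operatorname{rank}}
\def\Sym{\operatorname{Sym}}
\def\UU{\mathbb U}
\def\QQ{\mathbb Q}
\def\OO{\mathcal O}

\begin{document}

\title[Volume forms and general type]{Minimal differential equations preserve a volume form or are of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a minimal type, of any order, in a differentially closed field of characteristic zero. We show that either $p$ preserves an algebraic volume form, which is to say that the Galois group of its differential tangent space has finite determinant, or $p$ is of general type in the sense of birational geometry. Analogues of the theorems of de Franchis and Hurwitz follow. If $p$ preserves no volume form, then it has only finitely many realisations in each finitely generated differential field, and the number of its birational automorphisms is bounded in terms of the order and degree of the equation. The main tool is a zero estimate which forces certain base loci to be differential subvarieties.
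\end{abstract}

\maketitle

\section{Introduction}

\noindent
Our subject is the structure of minimal types in differentially closed fields of characteristic zero. Such a type is nonorthogonal to the constants, nonorthogonal to a Manin kernel, or geometrically trivial~\cite{HS,PZ}. The first two classes are well understood, but the third is defined only by the absence of structure. One would like trivial types to behave as varieties of general type do, and in particular to satisfy finiteness theorems. Hrushovski proved that in order one they are $\aleph_0$-categorical (see~\cite{FM}). This fails in order three, because of the $j$-function~\cite{FS}, and the question of what replaces it is open; see~\cite{CFN,FLLN}.

Chatzidakis, Harrison-Trainor and Moosa~\cite{CHM} pursued the analogy between differential-algebraic and complex geometry by studying differential jet spaces at a generic point. We show that one invariant of the first jet space, the determinant of its Galois group, can force a minimal type to be of general type in a literal sense.

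Let $k$ be a differentially closed field with derivation $\delta$, and let $p=\tp(a/k)$ have finite \emph{order} $n$, the transcendence degree of $L=k\langle a\rangle$ over $k$. A \emph{model} of $p$ is a smooth projective variety $X$ over $k$ with function field $L$. Its \emph{polar divisor} $P_X$ is the least effective divisor with $\delta(\OO_X)\subseteq\OO_X(P_X)$.

\begin{definition}\label{def}
We say that $p$ \emph{preserves a volume form} if there are a finite extension $L'$ of $L$ and a nonzero element of $\bigwedge^n\Omega_{L'/k}$ whose Lie derivative along $\delta$ is zero. We say that $p$ is \emph{of general type} if there are $\ell,v>0$ such that $\vol(K_X+\ell P_X)\geq v$ for every model $X$ of $p$.
\end{definition}

If $x_1,\dots,x_n$ is a transcendence basis of $L$ and $\alpha=\sum_i\partial(\delta x_i)/\partial x_i$, the first condition asks for a nonzero solution of $\delta g=-\alpha g$ that is algebraic over $L$. Classically this is an algebraic Jacobi multiplier. Equivalently, the determinant has finite image on the Galois group over $L$ of the differential tangent space at $a$.

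We prove the following dichotomy.

\begin{theorem}\label{main}
A minimal type that preserves no volume form is geometrically trivial and of general type.
\end{theorem}

Triviality follows easily from the known classification, so the content is general type. There is no restriction on the order, on the coefficients, or on the singularities of the equation. The necessary geometry is collected in~\S\ref{prelims}, together with a new zero estimate (Proposition~\ref{zero}), and the theorem is proved in~\S\ref{proofsect}.

In terms of differential fields, the theorem has the following consequences, which are deduced in~\S\ref{finite}.

\begin{corollary}\label{franchis}
Suppose $p=\tp(a/k)$ is minimal of order $n$ and preserves no volume form.
\begin{itemize}
\item[(a)] Every finitely generated differential field extension of $k$ contains only finitely many realisations of $p$.
\item[(b)] Let $X$ be a model of $p$, and $A$ a very ample divisor with $A-K_X$ and $A-P_X$ linearly equivalent to effective divisors. There is $N$, depending only on $n$ and $A^n$, such that every differential field $L_0$ with $k\subsetneq L_0\subseteq k\langle a\rangle$ has $[k\langle a\rangle:L_0]\leq N$. Moreover, $k\langle a\rangle$ has at most $N$ differential automorphisms over $k$, and if $\acl(ka)$ contains finitely many realisations of $p$ then it contains at most $N$.
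\end{itemize}
\end{corollary}

For polynomial systems the hypothesis on volume forms can be read off from the equations.

\begin{corollary}\label{poly}
Let $k_0$ be a differential field, let $n\geq2$, and let $f_1,\dots,f_n\in k_0[x_1,\dots,x_n]$. Suppose that the system $\delta x_i=f_i(x)$ is strongly minimal and that $\sum_i\partial f_i/\partial x_i\notin k_0$. Then every finitely generated differential field extension of $k_0$ contains only finitely many solutions that are not algebraic over $k_0$.
\end{corollary}

As far as we know, finiteness statements of this kind were available in order one~\cite{HI,FM}, and in higher order for particular classes of equations whose algebraic relations had been determined, such as the generic Painlev\'e equations~\cite{NP} and the Schwarzian equations of~\cite{FS,CFN}. For foliations on surfaces there are bounds on automorphism groups, and a theory of the analogous adjoint divisors~\cite{CF,PS,SS}. That theory rests on the reduction of singularities and birational classification of foliated surfaces. We use nothing of this sort.

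The first alternative in the dichotomy is needed even for trivial types, as the first Painlev\'e equation shows (Remark~\ref{painleve}). We do not prove Corollary~\ref{franchis}(a) for the trivial types that fail to be of general type. Nor do we prove $\aleph_0$-categoricity: part~(a) leaves room for infinitely many realisations in $\acl(ka)$, provided that they generate an infinite extension of $k\langle a\rangle$.

Two ideas in the proof are borrowed. Differentiating sections with respect to a generic point is due to Ein, K\"uchle and Lazarsfeld~\cite{EKL}. The use of a $\mathbb P^1$-bundle over $X\times X$, with a determinant that vanishes too much along the diagonal, comes from OpenAI's proof of canonical non-vanishing; we follow the Wronskian form of that idea described by Cao and P\u aun~\cite{CaoP}. That proof concerns varieties with pseudoeffective canonical divisor, whereas our models are often rational. What we add is a way of making the derivation control base loci, rational curves and the slopes of the cotangent bundle. The zero estimate that does this has the general shape of those in transcendence theory~\cite{Ph}, and uses the Toeplitz determinants familiar from Pad\'e approximation.

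\medskip

All fields have characteristic zero, and differential fields have one derivation.

\bigskip
\section{Preliminaries on $D$-varieties and linear systems}\label{prelims}

\noindent
We fix a saturated differentially closed field $(\UU,\delta)$ in which $k$ is small. Varieties are irreducible and are identified with their $\UU$-points. \emph{Generic} means generic over $k$ unless another field is named. Results quoted from complex projective geometry apply by the Lefschetz principle.

By a \emph{$D$-variety} we mean a smooth projective variety $Z$ over $k$, with a derivation $\delta$ of $k(Z)$ extending that of $k$. Poles are allowed. The derivation extends to $\UU(Z)$, compatibly with $\delta$ on $\UU$, and a product of $D$-varieties is a $D$-variety. If $u$ is a local equation of the polar divisor $P_Z$, then by induction
\begin{equation}\label{poles}
\delta^i(\OO_Z)\subseteq u^{-2i}\OO_Z.
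\end{equation}
A subvariety $Y\not\subseteq P_Z$, defined over $\UU$, is \emph{invariant} if $\delta$ preserves the maximal ideal of $\OO_{Z,Y}$. In that case $\delta$ does not lower the order of vanishing along $Y$. Invariant points are called \emph{sharp}. If $Y$ is invariant and defined over a small differential field $F\supseteq k$, then $\delta$ induces a derivation of $F(Y)$, so $Y$ has a sharp point that is generic over $F$. The realisations of a type correspond to the generic sharp points of any of its models.

\begin{fact}\label{mt}
Let $p$ be a minimal type of order $n$ over $k$, with model $X$.
\begin{itemize}
\item[(a)] No invariant subvariety $Y\subset X$ with $0<\dim Y<n$ contains a generic point of $X$. No differential field between $\UU$ and $\UU(X)$ has transcendence degree strictly between $0$ and $n$ over $\UU$.
\item[(b)] Whether $p$ preserves a volume form is unchanged by passing to an interalgebraic type, or to the nonforking extension over a larger differentially closed field. If $p$ is not trivial then it preserves a volume form.
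\item[(c)] If $p$ is trivial, $a\models p$, and the tuples $a,b,w$ are pairwise independent over $k$, then they are independent over $k$.
\end{itemize}
\end{fact}

\begin{proof}
These are standard. An exception to (a) would give a nonalgebraic forking extension of $p$.

For (b), taking norms shows that $p$ preserves a volume form if and only if $\delta g=-r\alpha g$ has a nonzero solution in $k(X)$ for some $r\geq1$. For $g$ of a given degree this is a first order condition, so model completeness gives invariance under extension of $k$. Invariance under interalgebraicity is clear. After extending $k$, a nontrivial $p$ is interalgebraic with the generic type of the constants or of a Manin kernel~\cite{HS}. Each of these is the group of sharp points of an algebraic $D$-group~\cite{Bu2}. The translation invariant top forms of such a group form a $k$-line that is stable under the Lie derivative. As $k$ is differentially closed, this line contains a nonzero form with Lie derivative zero.

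For (c), suppose $a\in\acl(kbw)$. Take a Morley sequence $aw,a_1w_1,a_2w_2,\dots$ over $\acl(kb)$, and let $F=\acl(kww_1w_2\dots)$. Then $a\notin F$. Since a canonical base is definable from a Morley sequence, $a\in\acl(Fa_1\dots a_l)$ for some $l$. For the same reason we may replace $F$ here by $k$ together with a Morley sequence in $\tp(aa_1\dots a_l/F)$, independent from $aa_1\dots a_l$ over $F$. By triviality, $a$ is then algebraic over $k$ and either one $a_i$ or one entry of that sequence. Both are impossible.
\end{proof}

We turn to linear systems, for which see~\cite{Laz}. Divisors have rational coefficients, and $D\leq D'$ means that $D'-D$ is $\QQ$-linearly equivalent to an effective divisor. The divisor classes that we name are defined over $k$, but their sections are taken over $\UU$. The integer $m$ is always sufficiently large and divisible.

Let $D$ be a big divisor on a smooth projective variety $Z$ of dimension $d$. Its augmented base locus $\mathbf B_+(D)$ is a proper closed subset defined over $k$. For $y\in Z$, let $\epsilon(D;y)$ be the supremum of the ratios $j/m$ such that $H^0(mD)$ generates the $j$-jets at $y$. For $z$ generic, put $\epsilon(D)=\epsilon(D;z)$, and let $\tau(D)$ be the supremum of the multiplicities at $z$ of the effective divisors $E\sim_\QQ D$. For a subvariety $Y$ of dimension $e$, the \emph{restricted volume} is
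$$\deg_DY=\limsup_m\frac{\dim\big(H^0(Z,mD)|_Y\big)}{m^e/e!}.$$
Thus $\vol(D)=\deg_DZ$. The functions $\epsilon$, $\tau$ and $\vol^{1/d}$ are positive, homogeneous of degree one, and monotone for $\leq$. We write $mN_m$ for the moving part of $|mD|$ on a resolution of its base locus.

\begin{fact}\label{ag}
With this notation, the following hold.
\begin{itemize}
\item[(a)] $\epsilon(D)^d\leq\vol(D)\leq\tau(D)^d$, and $\deg_DY\geq\epsilon(D;y)^{\dim Y}$ for $y\in Y$.
\item[(b)] If $Y\not\subseteq\mathbf B_+(D)$ has strict transforms $Y_m$, then $\deg_DY=\lim_m N_m^{\dim Y}\cdot Y_m$.
\item[(c)] Let $z$ be generic. If $z$ is an isolated point of the intersection of the effective divisors $E\sim_\QQ D$ of multiplicity at least $t$ at $z$, then $\epsilon(D)\geq t$.
\item[(d)] If $\eta>0$ and $K_Z+\eta D$ is not pseudoeffective, then for each $m$ there is a curve $R$ through a generic point with $N_m\cdot R\leq 2d/\eta$. In particular $\epsilon(D)\leq2d/\eta$.
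\end{itemize}
\end{fact}

Part (a) is a count of jets, and (b) is~\cite[Theorem 2.13]{ELMNP}. In (c) the hypothesis shows that $N_m$ has Seshadri constant at least $t$ at $z$, and one applies~\cite[\S6]{ELMNP}. In (d), $K+\eta N_m$ is not pseudoeffective on the resolution, so by~\cite{BDPP} it is negative on a covering family of curves. The curve $R$ is then given by the Miyaoka--Mori theorem~\cite[II.5.8]{Kollar}.

We will also use Wronskians. Let $\mathcal L$ be a line bundle on a smooth $d$-fold, and let $h=\binom{j+d}{d}$. The determinant of the $j$-jets of $h$ sections of $\mathcal L$ is a section of
\begin{equation}\label{wronsk}
\mathcal L^{\otimes h}\otimes K^{\otimes hj/(d+1)}.
\end{equation}
If $i$ of the sections vanish to order at least $l$ along a subvariety, then this determinant vanishes there to order at least $i(l-j)$.

For the rest of the section $Z$ is a $D$-variety of dimension $d$, $D$ is a big divisor, and $W$ is a finite union of invariant subvarieties. Let $|D|_t$ be the set of effective divisors $E\sim_\QQ D$ of multiplicity at least $t$ along each component of $W$, and let $B_t$ be the intersection of their supports. The closed sets $B_t$ increase with $t$. By noetherianity, $B_t$ is the common zero set of the sections of $mD$ that vanish to order at least $mt$ along $W$.

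The next two lemmas say that a subvariety of $B_t$ acquires a definite multiplicity when $t$ is increased. The first is the method of~\cite{EKL}.

\begin{lemma}\label{ekl}
Suppose $W=\{z\}$ with $z$ a generic sharp point, and let $Y\ni z$ be a subvariety of codimension $c\geq1$.
\begin{itemize}
\item[(a)] If $Y\subseteq B_t$, then every member of $|D|_{t+s}$ has multiplicity at least $s$ along $Y$.
\item[(b)] $\vol(D)\leq2^d\,\tau(D)^c\deg_DY$.
\end{itemize}
\end{lemma}

\begin{proof}
A $k$-linear derivation of $\UU$ acts on $H^0(Z,mD)$ and on the local rings of $Z$ by differentiating coefficients. As $Y$ contains a generic point, $\OO_{Z,Y}$ is a localisation of $\UU\otimes_kk(Z)$. Let $\mathfrak m$ be its maximal ideal. In characteristic zero the conormal map $\mathfrak m/\mathfrak m^2\to\Omega_{\UU/k}\otimes\UU(Y)$ is injective, so we can choose such derivations $\partial_1,\dots,\partial_c$ that span the dual of $\mathfrak m/\mathfrak m^2$. If a section $\sigma$ has order exactly $i$ along $Y$, then $\partial^\beta\sigma|_Y\neq0$ for some $|\beta|=i$. Each $\partial_j$ lowers the order at $z$ by at most one, and (a) follows.

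For (b), filter $H^0(mD)$ by the order along $Y$, which is at most $m\tau(D)$ for a nonzero section. The map $\sigma\mapsto(\partial^\beta\sigma|_Y)_{|\beta|=i}$ is $\UU$-linear and injective on the $i$th graded piece. Hence
$$h^0(mD)\leq\binom{\lfloor m\tau(D)\rfloor+c}{c}\dim\big(H^0(mD)|_Y\big),$$
and in the limit $\vol(D)\leq\binom dc\tau(D)^c\deg_DY$.
\end{proof}

\begin{lemma}\label{mult}
Given $d$ and $\kappa,t,t'>0$ with $t<t'$, there is $s>0$ with the following property. Suppose that $y\in B_t$, that $\epsilon(D;y)\geq\kappa$, and that $D-K_Z$ is $\QQ$-linearly equivalent to an effective divisor missing $y$. Then every member of $|D|_{t'}$ has multiplicity at least $s$ at $y$.
\end{lemma}

\begin{proof}
Let $\theta>0$ be rational and $s\leq\kappa/2$. Suppose $\sigma\in H^0(mD)$ has order at least $mt'$ along $W$ and order $o<sm$ at $y$. Replacing $\sigma$ by a power, we may take $m$ as large and divisible as we like. Put
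$$j=\lfloor\kappa\theta m/2\rfloor,\qquad h=\binom{j+d}d,\qquad h'=\binom{j+o+d}d.$$
Choose $h$ sections of $\theta mD$ that give a basis of the $j$-jets at $y$. Their products with $\sigma$ have independent $(j+o)$-jets at $y$. As $j+o\leq\kappa(1+\theta)m/2$, we can extend these products to $h'$ sections of $(1+\theta)mD$ that give a basis of the $(j+o)$-jets.

Their Wronskian does not vanish at $y$, and it has order at least $h(mt'-j-o)$ along $W$. Add a multiple of the given effective divisor to its zero divisor, and rescale. By~(\ref{wronsk}) we obtain an effective $E\sim_\QQ D$ that misses $y$ and has multiplicity at least
$$\Big(\frac{j}{j+o}\Big)^d\cdot\frac{mt'-j-o}{(1+\theta)m+j+o}$$
along $W$. If first $\theta$ and then $s$ are chosen small enough, this exceeds $t$, contradicting $y\in B_t$.
\end{proof}

Here is the zero estimate. It says that when $D$ is large compared with the polar divisor, a component of the base locus that is not invariant has very small degree.

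\begin{proposition}\label{zero}
Suppose $D\sim_\QQ TP_Z+G$, with $T>0$ rational and $G$ effective. Let $0<t_0<t_1$ and $\rho=t_1/t_0$. Let $Y$ be an irreducible component of $B_{t_1}$, of codimension $c\geq1$, not contained in $P_Z\cup G\cup\mathbf B_+(D)$. Suppose that every member of $|D|_{t_0}$ has multiplicity at least $s>0$ along $Y$. Then
\begin{itemize}
\item[(a)] $s^c\deg_DY\leq\vol(D)$, and
\item[(b)] if $Y$ is not invariant, then $\frac12T(\rho-1)(\rho s)^{c-1}\deg_DY\leq\vol(D)$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\sigma_0\in H^0(mD)$ not vanishing on $Y$. Let $\mathfrak a\subset\OO_{Z,Y}$ be generated by the functions $g=\sigma/\sigma_0$, where $\sigma\in H^0(mD)$ has order at least $mt_1$ along $W$. This ideal is primary to the maximal ideal. Its Samuel multiplicity $e(\mathfrak a)$ satisfies the B\'ezout inequality
\begin{equation}\label{bezout}
e(\mathfrak a)\,(N_m^{d-c}\cdot Y_m)\leq m^cN_m^d\leq m^c\vol(D).
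\end{equation}
To see this, regard $c$ general such $\sigma$ as sections of $mN_m$, and intersect their divisors one at a time. Before each step discard the components that lie in the common zero set of all the $\sigma$. These components do not contain $Y_m$, and they have nonnegative degree because $N_m$ is nef. The final cycle contains $Y_m$ with multiplicity $e(\mathfrak a)$. Since $e(\mathfrak a)\geq(ms)^c$, part (a) follows from~(\ref{bezout}) and Fact~\ref{ag}(b).

For (b), fix a rational $\rho'\in(1,\rho)$, and put $s'=\rho's$ and $\theta=T(\rho'-1)/2$.

\begin{claim}\label{toeplitz}
Each of the above generators $g$ satisfies $\ord_Y(\delta^bg)+bs'/\theta\geq ms'$ for all $b\geq0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{toeplitz}]
Write $g_i=\delta^ig/i!$, with $g_i=0$ for $i<0$. If the claim fails, there is an irrational $\lambda>s'/\theta$ such that the minimum of $\ord_Y(g_i)+\lambda i$ is less than $ms'$. This minimum is attained at a unique index $b$. We have $b<m\theta$ and $o:=\ord_Y(g_b)<ms'$. For $l\geq1$ consider
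$$S_l=\det(g_{b+i-j})_{1\leq i,j\leq l}.$$
In each term of the determinant the indices add up to $lb$. So the diagonal term has strictly smaller order than all the others, and $\ord_YS_l=lo$.

Next we bound the poles of $S_l$. The map $\Phi(f)=\sum_i\delta^i(f)\xi^i/i!$ is a ring homomorphism into power series in $\xi$. Let $f,f_0$ represent $\sigma,\sigma_0$ in a local trivialisation, so that $\Phi(f)=\Phi(f_0)\Phi(g)$. On pairs of polynomials with $\deg Q<l$ and $\deg Q_0<b$, consider the linear map
$$(Q,Q_0)\longmapsto Q\,\Phi(f)+Q_0\,\Phi(f_0)\pmod{\xi^{l+b}}.$$
Factoring out multiplication by $\Phi(f_0)$ shows that its determinant is $\pm f_0^{l+b}S_l$. Let $u$ be a local equation of $P_Z$, and substitute $u^2\xi$ for $\xi$ in $\Phi$. This multiplies $S_l$ by $u^{2lb}$, and by~(\ref{poles}) it makes all entries of the matrix regular. Moreover, as $W$ is invariant, $l$ of the columns vanish to order at least $mt_1$ along $W$. So the functions $u^{2lb}f_0^{l+b}S_l$ define a section of
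$$(l+b)mD+2lbP_Z$$
with order $lo$ along $Y$ and order at least $lmt_1$ along $W$.

Divide its divisor by $lm$ and add $\frac{2b}{mT}G$. The result is $\QQ$-linearly equivalent to $\big(1+\frac bl+\frac{2b}{mT}\big)D$, and for large $l$ this coefficient is less than $\rho'$. Adding a multiple of the divisor of $\sigma_0$, we get an effective $E\sim_\QQ\rho'D$ with multiplicity at least $t_1$ along $W$ and multiplicity $o/m<\rho's$ along $Y$. Then $E/\rho'\in|D|_{t_0}$ contradicts the hypothesis.
\end{proof}

Now suppose $Y$ is not invariant, and let $(\widehat\OO,\mathfrak m)$ be the completion of $\OO_{Z,Y}$. The maps $\mathfrak m^{i+1}/\mathfrak m^{i+2}\to\mathfrak m^i/\mathfrak m^{i+1}$ induced by $\delta$ are differentiation in a nonzero direction, so they are surjective. By completeness there is $x\in\mathfrak m$ with $\delta x=1$. It follows that $\widehat\OO=\OO_0[[x]]$, where $\OO_0=\ker\delta$ is regular of dimension $c-1$. (This is Zariski's lemma; the retraction onto $\OO_0$ is $f\mapsto\sum_i(-x)^i\delta^if/i!$.)

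If $g=\sum_br_bx^b$ with $r_b\in\OO_0$, then $b!\,r_b\equiv\delta^bg$ modulo $x$, so $\ord r_b\geq\ord_Y\delta^bg$. Give $x$ the weight $s'/\theta$, and give a regular system of parameters of $\OO_0$ the weight $1$. By Claim~\ref{toeplitz}, every element of $\mathfrak a$ has weight at least $ms'$. Counting monomials of weight less than $ims'$ bounds the colength of $\mathfrak a^i$ from below, and gives
$$e(\mathfrak a)\geq m^c\,\theta\,(s')^{c-1}.$$
Insert this in~(\ref{bezout}), and let $m\to\infty$ and $\rho'\to\rho$.
\end{proof}

\bigskip
\section{The proof of Theorem~\ref{main}}\label{proofsect}

\noindent
Triviality was shown in Fact~\ref{mt}(b). For general type we prove a uniform statement, which will also give the bound in Corollary~\ref{franchis}(b).
\begin{itemize}
\item[$(*)$] For all $n$ and $C\geq1$ there is an integer $\ell>0$ with the following property. Let $p$ be a minimal type of order $n$ that preserves no volume form. If $X$ is a model of $p$, and $\tau(P_X+H)\leq C$ for some ample $\QQ$-divisor $H$, then $\vol(K_X+\ell P_X)\geq\ell^{-n}$.
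\end{itemize}

To see that $(*)$ suffices, fix a model $X_0$ and an ample $A\geq P_{X_0}$. If $\pi:X\to X_0$ is a morphism of models, then $\pi_*P_X=P_{X_0}$, so $\tau(P_X+H)\leq\tau(2A)$ for all small $H$. Thus one $\ell$ works for all models that dominate $X_0$. Every model is dominated by one of these, and volumes do not decrease under birational pushforward.

The case $n=1$ of $(*)$ is easy. If $P_X=0$, then $X$ descends to the constants as a $D$-variety~\cite{Bu1}, so $p$ is not trivial. Otherwise $\deg(K_X+3P_X)\geq1$.

From now on $p$ is a minimal type of order $n\geq2$, $X$ is a model of $p$, and $P=P_X$. We first show that a failure of $(*)$ yields a divisor $M$ on $X$, of volume about one, in comparison with which $P$ and $\pm K_X$ are negligible. We then use $M$ to produce a volume form.

\begin{lemma}\label{balanced}
For each $\lambda>0$ there is $\kappa(n,\lambda)\in(0,1)$ with the following property. If $D$ is a big divisor on $X$, and $D\geq TP$ and $\tau(D)\leq\lambda T$ for some rational $T>0$, then $\epsilon(D)\geq\kappa(n,\lambda)\tau(D)$.
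\end{lemma}

\begin{proof}
Let $W=\{z\}$ with $z$ a generic sharp point, and write $\tau=\tau(D)$. Put $a_1=1/2$, and choose $a_2,\dots,a_n>0$ successively so small that
$$\Big(\frac{a_i}{2a_{i+1}}-1\Big)\Big(\frac{a_i}2\Big)^{n}>2^{n+1}\lambda.$$
By Fact~\ref{ag}(c) it is enough to show that $z$ is isolated in $B_{a_n\tau}$.

If it is not, then the $n$ sets $B_{a_i\tau}$ all have dimension between $1$ and $n-1$ at $z$. So for some $i$, the sets $B_{a_{i+1}\tau}$ and $B_{a_i\tau}$ have a common component $Y\ni z$ with $0<\dim Y<n$. It is not invariant, by Fact~\ref{mt}(a). Lemma~\ref{ekl}(a) allows us to apply Proposition~\ref{zero}(b) with $s=a_{i+1}\tau$, $t_0=2s$ and $t_1=a_i\tau$. Together with Lemma~\ref{ekl}(b), this gives
$$\frac T2\Big(\frac{a_i}{2a_{i+1}}-1\Big)\Big(\frac{a_i\tau}2\Big)^{c-1}\leq2^n\tau^c,$$
where $c$ is the codimension of $Y$. As $\tau\leq\lambda T$, this contradicts the choice of $a_{i+1}$.
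\end{proof}

For an integer $T\geq1$, call a big divisor $M$ on $X$ \emph{$T$-adapted} if $M-TP$ and $M-TK_X$ are big and $\frac12\leq\tau(M)\leq1$. By Lemma~\ref{balanced}, such an $M$ satisfies
\begin{equation}\label{kappa}
\epsilon(M)\geq\kappa:=\kappa(n,1)/2.
\end{equation}

\begin{lemma}\label{adapted}
Given $n$, $C$ and $T$, the following holds for all large $\ell$. If $\tau(P+H)\leq C$ for some ample $H$, and $\vol(K_X+\ell P)<\ell^{-n}$, then $X$ has a $T$-adapted divisor.
\end{lemma}

\begin{proof}
We first find a big divisor $D=K_X+(\ell-1)P+uH$, with $u>0$, and some $\eta\in(0,1)$, such that $M_1=P+\eta H+D$ satisfies
$$\epsilon(M_1)\leq 2n/(\ell-1).$$
If $K_X+(\ell-1)P$ is pseudoeffective, take $u$ and $\eta$ small. Then $\vol(M_1)<\ell^{-n}$ by continuity, and Fact~\ref{ag}(a) applies. Otherwise there is a real $u_0>0$ such that $D_0=K_X+(\ell-1)P+u_0H$ lies on the boundary of the pseudoeffective cone. Then
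$$K_X+(\ell-1)(P+D_0)=\ell D_0-u_0H$$
is not pseudoeffective. So neither is $K_X+(\ell-1)M_1$, if $u$ is slightly larger than $u_0$ and $\eta$ is small, and Fact~\ref{ag}(d) applies.

For rational $x\in[0,1]$ put $M_x=P+\eta H+xD$, so that $P\leq M_x\leq M_1$. If $\tau(M_x)\leq2C$, then for large $\ell$ Lemma~\ref{balanced} gives
\begin{equation}\label{step}
\tau(M_x)\leq\frac{2n}{(\ell-1)\kappa(n,2C)}\leq\frac1{2T}\leq C.
\end{equation}
As $M_0$ is big, there is an integer $N$ with $D\leq NM_0$, and then $M_{x+1/N}\leq2M_x$. Starting from $\tau(M_0)\leq C$, induction shows that~(\ref{step}) holds for $x=0,\frac1N,\dots,1$. Now $M_1-P$ and $M_1-K_X$ are big, and $\tau(M_1)\leq1/(2T)$. So a suitable multiple of $M_1$ is $T$-adapted.
\end{proof}

It remains to show that if $T$ is large in terms of $n$, and $X$ has a $T$-adapted divisor, then $p$ preserves a volume form. Fix a $T$-adapted divisor $M$. Below, $C_1,C_2,\dots$ are positive constants that depend only on $n$.

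We use slopes $\mu$ with respect to a movable curve class. Harder--Narasimhan filtrations exist for these, and $\mu_{\max}$ is additive on tensor products~\cite{GKP}.

\begin{lemma}\label{slope}
For every nonzero movable class $\gamma$ on $X$,
$$\mu_{\max}(\Omega_X)\leq\max\{0,\ (K_X+2n^2P)\cdot\gamma\}.$$
\end{lemma}

\begin{proof}
Let $\mu_1>\dots>\mu_l$ be the Harder--Narasimhan slopes of the tangent sheaf $\mathcal T$. Since $\mu_{\max}(\Omega_X)=-\mu_l$, we may assume that $\mu_l<0$. We claim that $\mu_i-\mu_{i+1}\leq2P\cdot\gamma$ whenever $\mu_i>0$.

Suppose not, and let $\mathcal F$ be the $i$th term of the filtration. For a local vector field $\partial$, the commutator $[\delta,\partial]$ is a section of $\mathcal T(2P)$. The induced map $\mathcal F\to(\mathcal T/\mathcal F)(2P)$ is $\OO_X$-linear, so it vanishes by comparison of slopes. Hence the field of rational functions killed by $\mathcal F$ is stable under $\delta$. On the other hand, $\mu_{\min}(\mathcal F)>0$ and $2\mu_{\min}(\mathcal F)>\mu_{\max}(\mathcal T/\mathcal F)$. By the theorem of Campana and P\u aun~\cite{CP}, these two inequalities imply that $\mathcal F$ is a foliation with algebraic leaves. So that field has transcendence degree $n-\rank\mathcal F$, contradicting Fact~\ref{mt}(a).

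The claim gives $\mu_1\leq2nP\cdot\gamma$. Hence $-K_X\cdot\gamma\leq\mu_l+2n^2P\cdot\gamma$.
\end{proof}

\begin{lemma}\label{sections}
If $0\leq i\leq Tm$ and $\mathcal E=\Sym^i\Omega_X\otimes\OO_X(4mM)$, then
$$h^0(\mathcal E)\leq C_1m^n\rank\mathcal E.$$
\end{lemma}

\begin{proof}
Let $\pi$ be the blow-up of a generic point $z$, with exceptional divisor $E$. As $M$ is big and $\tau(M)\leq1$, the divisor $\pi^*M-2E$ is not pseudoeffective. By~\cite{BDPP} there is a movable class $\tilde\gamma$ with $E\cdot\tilde\gamma=1$ and $\pi^*M\cdot\tilde\gamma<2$. Let $\gamma=\pi_*\tilde\gamma$. A line bundle with a nonzero section of order at least $l$ at $z$ has degree at least $l$ on $\gamma$. Also $P\cdot\gamma$ and $K_X\cdot\gamma$ are at most $2/T$, so Lemma~\ref{slope} gives $\mu_{\max}(\mathcal E)\leq(4n^2+10)m$.

For a nonzero subspace $V\subseteq H^0(\mathcal E)$, let $r(V)$ be the rank of the subsheaf that it generates. Choose $V$ maximising $\nu=\dim V/r(V)$. As $k$ is algebraically closed, we can take $V$ to be defined over $k$. The saturation $\mathcal G$ of the subsheaf generated by $V$ is then a subbundle near $z$, of rank $r=r(V)$.

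Let $l\geq0$ be largest with $\binom{l+n-1}{n}\leq\nu/2$. The elements of $V$ of order at least $l$ at $z$ form a subspace $V'$ of dimension at least $r\nu/2$. By the maximality of $\nu$, we have $r(V')\geq r/2$. So there are $r$ generically independent elements of $V$ of which at least half lie in $V'$. Their exterior product is a nonzero section of $\det\mathcal G$ of order at least $rl/2$ at $z$. Hence $l/2\leq\mu(\mathcal G)\leq\mu_{\max}(\mathcal E)$, and so $\nu<2\binom{l+n}{n}\leq C_1m^n$. Finally, $h^0(\mathcal E)\leq\nu\rank\mathcal E$.
\end{proof}

So far $K_X$ is only bounded above in terms of $M$. The next lemma bounds it below.

\begin{lemma}\label{psef}
Let $\eta>0$. If $T$ is large enough in terms of $n$ and $\eta$, then $K_X+\eta M$ is pseudoeffective.
\end{lemma}

\begin{proof}
Let $Z=X^{r+1}$, of dimension $d=n(r+1)$, with co-ordinates $x_0,\dots,x_r$. Let $D$ be the sum of the pullbacks of $M$, and let $W$ be the union of the invariant subvarieties $x_0=x_j$, for $1\leq j\leq r$. We have $\vol(D)\leq d!$. At a point all of whose co-ordinates are generic, we have $\epsilon(D;\cdot)\geq\kappa$ by~(\ref{kappa}). Such points lie outside $P_Z$ and $\mathbf B_+(D)$, and outside suitable effective divisors equivalent to $D-TP_Z$ and to $D-K_Z$.

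For $t\leq1$, Lemma~\ref{sections} shows that vanishing to order $mt$ along one component of $W$ imposes at most
$$h^0(mM)^{r-1}\sum_{i<mt}h^0\big(\Sym^i\Omega_X\otimes\OO_X(2mM)\big)\leq h^0(mM)^{r-1}\,C_1m^n(mt+1)^n$$
conditions on $H^0(mD)$. That space has dimension $h^0(mM)^{r+1}$, and $\vol(M)\geq\kappa^n$. So $B_{t_*}\neq Z$ for $t_*=C_2r^{-1/n}$, where $C_2\leq1$ is small enough. As $n\geq2$, we can fix $r$, depending only on $n$ and $\eta$, such that $rt_*/2>2n/\eta$.

Suppose that $K_X+\eta M$ is not pseudoeffective. Choose $m$ such that $B_{t_*/2}$ is cut out by the sections of $mD$ of order at least $mt_*/2$ along $W$. Let $R\subset X$ be the curve given by Fact~\ref{ag}(d) for $M$ and this $m$. Restrict one of those sections to $X\times\{(x_1,\dots,x_r)\}$, where the $x_j$ are general points of $R$. The restriction is a section of $mM$ of order at least $mt_*/2$ at each $x_j$. The moving part of $|mM|$ has degree at most $2nm/\eta$ on $R$, so the restriction vanishes on $R$. Hence
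$$R^{r+1}\subseteq B_{t_*/2}.$$

Put $e=t_*/(4d)$, and consider the sets $B_t$ for $t=t_*/2+2ie$, with $0\leq i\leq d$. By dimension, two consecutive ones, say $B_t$ and $B_{t+2e}$, have a common component $Y\supseteq R^{r+1}$. This $Y$ is a proper subvariety of $Z$ defined over $k$. It dominates each factor, because $R$ contains a generic point. Lemma~\ref{mult}, applied at sufficiently general points of $Y$, gives $s>0$, depending only on $n$ and $r$, such that every member of $|D|_{t+e}$ has multiplicity at least $s$ along $Y$. Also $\deg_DY\geq\kappa^d$. So for large $T$ the inequality in Proposition~\ref{zero}(b), with $t_0=t+e$ and $t_1=t+2e$, is false. Therefore $Y$ is invariant.

We show that this contradicts minimality. Let $U\subseteq X\setminus P$ be a nonempty affine open set over $k$. For each $y\in R$ that is generic in $X$, the map
$$g\longmapsto\sum_i(\delta^ig)(y)\,\xi^i/i!$$
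is a differential embedding of $k[U]$ into $\big(\UU((\xi)),d/d\xi\big)$. Its restriction to $k$ does not depend on $y$. So it defines a realisation $\hat y$ of $p$ in this extension of $k$, and distinct points $y$ give distinct realisations. There are more than $|k|$ such points, so by minimality we can choose $\hat y_0,\dots,\hat y_r$ independent over $k$. But the ideal of $Y$ in $k[U^{r+1}]$ is stable under $\delta$ and vanishes at $(y_0,\dots,y_r)$. It therefore vanishes at $(\hat y_0,\dots,\hat y_r)$, which is a generic point of $Z$. This is impossible, as $Y\neq Z$.
\end{proof}

We are now ready to produce the volume form.

\begin{proof}[Proof of $(*)$]
Suppose that $p$ preserves no volume form, so that it is trivial. We will choose integers $s$, $q$ and $T$, in that order and depending only on $n$, and derive a contradiction from the existence of a $T$-adapted divisor $M$. By Lemma~\ref{adapted} this proves $(*)$. We take $T\geq2(q+s)$, and large enough that, by Lemma~\ref{psef},
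\begin{equation}\label{twosided}
M+xK_X\text{ is big whenever }|x|\leq q+s.
\end{equation}

Let $Z^\circ\to X\times X$ be the $\mathbb G_m$-bundle whose fibre over $(x,y)$ consists of the isomorphisms from the canonical line at $y$ to the canonical line at $x$. Let $Z$ be its completion to a $\mathbb P^1$-bundle, with section at infinity $\Sigma$. Its dimension is $d=2n+1$. Fix a nonzero rational $n$-form $\omega$ over $k$, with Lie derivative $\alpha\omega$. It gives a fibre co-ordinate $\zeta$, the isomorphism being $\omega_y\mapsto\zeta\omega_x$. We make $Z$ a $D$-variety by
\begin{equation}\label{zeta}
\delta\zeta=\big(\alpha(y)-\alpha(x)\big)\zeta.
\end{equation}
This does not depend on $\omega$. For a local generator of the canonical bundle, the corresponding $\alpha$ has poles bounded by $2P$. So $P_Z\leq2(P_1+P_2)$, where subscripts denote pullback from the two factors. Put
$$D=2M_1+2M_2+q\Sigma.$$
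Then $D\geq TP_Z$, and decomposing by degree in $\zeta$ gives
\begin{equation}\label{sum}
H^0(Z,mD)=\bigoplus_{j=0}^{qm}H^0(2mM-jK_X)\otimes H^0(2mM+jK_X).
\end{equation}

By~(\ref{twosided}), for large divisible $m$ all the divisors $mM\pm jK_X$ with $0\leq j\leq qm$ have nonzero sections over $k$. (Write $M$ and $M\pm qK_X$ as one ample divisor plus effective divisors; the ample part absorbs the bounded rounding error.) So each tensor factor in~(\ref{sum}) contains a copy of $H^0(mM)$ and embeds in $H^0(3mM)$.

Let $z\in Z$ be a generic sharp point. Call a subvariety of $Z$ \emph{vertical} if it is a union of fibres of $Z\to X\times X$. A subvariety that is not vertical is generically finite over its image. From~(\ref{kappa}),~(\ref{sum}) and $\tau(M)\leq1$ we obtain, for subvarieties $Y\ni z$,
\begin{equation}\label{degrees}
\vol(D)\leq C_3q,\qquad \deg_DY\geq C_4,\qquad \deg_DY\geq C_4q\ \text{ if $Y$ is vertical.}
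\end{equation}
In particular $D$ is big, and $\tau(D)^d\geq\vol(D)\geq C_4q$.

\begin{claim}\label{vertical}
Every invariant subvariety $Y\ni z$ of positive dimension is vertical.
\end{claim}

\begin{proof}[Proof of Claim~\ref{vertical}]
Suppose $Y$ is not vertical. Let $(x,y,\zeta)$ be a sharp point of $Y$ that is generic over an algebraically closed differential field of definition $F\supseteq k$. Since $z\in Y$, this point is generic in $Z$ over $k$. So $\zeta\neq0,\infty$, and $x,y$ are realisations of $p$ that are independent over $k$. We have $\zeta\in\acl(Fxy)$, and $x,y$ are not both in $F$. By symmetry we may assume that $y\notin F$.

Then $y$ is independent from $Fx$ over $k$. This is clear if $x\in F$, and otherwise it is Fact~\ref{mt}(c). Choose a differentially closed $F'\supseteq F\langle x\rangle$ independent from $y$, and a nonzero $e\in F'$ with $\delta e=-\alpha(x)e$. By~(\ref{zeta}), the element $g=e/\zeta$ satisfies $\delta g=-\alpha(y)g$, and it is algebraic over $F'(y)$. By Fact~\ref{mt}(b), $p$ preserves a volume form, contrary to assumption.
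\end{proof}

\begin{claim}\label{jets}
If $2s>C_3/C_4$, $q$ is large in terms of $s$, and $T$ is large in terms of $q$, then $\epsilon(D)\geq2s$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{jets}]
Take $W=\{z\}$, and take $q$ so large that $\tau(D)>4^ds$. By Fact~\ref{ag}(c) it suffices to show that $z$ is isolated in $B_{2s}$. If it is not, then for some $t=2s\cdot4^i$ with $0\leq i\leq d-2$, the sets $B_t$ and $B_{4t}$ have a common component $Y\ni z$ with $0<\dim Y<d$. By Lemma~\ref{ekl}(a), every member of $|D|_{2t}$ has multiplicity at least $t$ along $Y$.

If $Y$ is vertical, then Proposition~\ref{zero}(a) and~(\ref{degrees}) give $2sC_4q\leq C_3q$, which is false. So $Y$ is not vertical, and by Claim~\ref{vertical} it is not invariant. Then Proposition~\ref{zero}(b) gives $TC_4/2\leq C_3q$, which is false for large $T$.
\end{proof}

Put $l=sm$ and $h=\binom{l+d}{d}$. By Claim~\ref{jets} there are sections $\sigma_1,\dots,\sigma_h$ of $mD$ that give a basis of the $l$-jets at $z$. We can take each of them to be defined over $k$ and to lie in one summand of~(\ref{sum}). Let $S$ be their Wronskian on $Z^\circ$. It is nonzero, and it is homogeneous for the action of $\mathbb G_m$, of some degree $J$ with $0\leq J\leq hqm$. The form $d\zeta/\zeta$ identifies the canonical bundle of $Z^\circ$ with the pullback of that of $X\times X$. So by~(\ref{wronsk}), with $b=hl/(d+1)$, we can write $S=\zeta^JS'$, where $S'$ is a nonzero section over $k$ of
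$$\OO_X\big(2hmM+(b-J)K_X\big)\boxtimes\OO_X\big(2hmM+(b+J)K_X\big).$$
Restrict $S'$ to $\{x\}\times X$, with $x$ generic. The restriction is nonzero, and by~(\ref{twosided}) its divisor is $\leq3hmM$. As $\tau(M)\leq1$, it has order at most $3hm$ at $x$. Hence, if $I\subset Z^\circ$ is the copy of $X$ given by the identity isomorphisms over the diagonal, then
\begin{equation}\label{upper}
\ord_IS\leq3hm.
\end{equation}

On the other hand, the conormal bundle of $I$ has a filtration with quotients $\Omega_X$ and $\OO_X$, and $mD$ restricts to $4mM$ on $I$. Since $2l\leq Tm$, Lemma~\ref{sections} shows that vanishing to order $2l$ along $I$ imposes at most $C_1m^n(2l)^{n+1}$ conditions on $H^0(mD)$. Since $h\geq s^nm^nl^{n+1}/d!$, this number is at most $h/2$ once $s^n\geq2^{n+2}C_1d!$. After a linear change of the $\sigma_i$, which only rescales $S$, at least half of them therefore vanish to order $2l$ along $I$. So
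$$\ord_IS\geq hl/2=shm/2.$$
If we also take $s>6$, this contradicts~(\ref{upper}). The proof of $(*)$, and of Theorem~\ref{main}, is complete.
\end{proof}

\bigskip
\section{Finiteness}\label{finite}

\noindent
We now deduce the corollaries. Both rest on the behaviour of $K_X$ and $P_X$ under a dominant rational map $\phi:V\dashrightarrow X$ of $D$-varieties that is compatible with the derivations.

Only finitely many prime divisors of $V$ are sent into codimension at least two. A divisorial valuation restricts to a divisorial or trivial valuation on a subfield. So, after blowing up $X$, we may assume that each prime divisor of $V$ dominates either $X$ or a prime divisor of $X$. We then say that $X$ is \emph{prepared} for $\phi$. Divisors are pulled back on the domain of $\phi$, whose complement has codimension at least two. Comparing local rings at prime divisors, and pulling back $n$-forms, we get
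\begin{equation}\label{pullback}
\phi^*P_X\leq P_V\qquad\text{and}\qquad\OO_V(\phi^*K_X)\hookrightarrow\Omega^n_V.
\end{equation}

In view of Theorem~\ref{main}, the following contains Corollary~\ref{franchis}(a).

\begin{proposition}\label{df}
A trivial minimal type $p$ of general type has only finitely many realisations in any finitely generated differential field extension $F$ of $k$.
\end{proposition}

\begin{proof}
The elements of $F$ that are differentially algebraic over $k$ form a finitely generated differential field, as does every intermediate differential field~\cite[Chapter II]{Kolchin}. So we may assume that $F=k(V)$ for a $D$-variety $V$. Fix a projective embedding of $V$ and a model $X_0$ of $p$. Realisations of $p$ in $F$ correspond to dominant maps $\phi:V\dashrightarrow X_0$ over $k$ that are compatible with the derivations. We first bound their degrees.

Let $\ell,v$ be as in Definition~\ref{def}, and let $A\geq K_{X_0}+\ell P_{X_0}$ be very ample. We also write $A$ for its pullbacks to higher models. Let $X\to X_0$ be prepared for $\phi$, and put $D=K_X+\ell P_X$. The normalised moving part $N_m$ of $|mD|$ satisfies $N_m\leq A$ and $N_m^n\geq v/2$. As $A$ and $N_m$ are nef, $A\cdot N_m^{n-1}\leq A^n$. Siu's inequality~\cite[Theorem 2.2.15]{Laz} says that $N_m-\lambda A$ is big when $N_m^n>n\lambda A\cdot N_m^{n-1}$. Hence $D\geq\lambda A$ for some $\lambda>0$ that does not depend on $\phi$.

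The degrees of the invertible subsheaves of $\Omega^n_V$ are bounded above. So~(\ref{pullback}) bounds the degree of $\phi^*D$, and hence that of $\phi^*A$, independently of $\phi$. It follows that all the maps $\phi$ belong to one definable family of dominant maps $V\dashrightarrow X_0$ compatible with the derivations.

If there were infinitely many, then by saturation the family would have a member $\psi$, with parameter $b$, that is not defined over $k$. Let $w$ be a sharp point of $V$ that is generic over $k\langle b\rangle$, and let $a=\psi(w)$. Then $a$ realises $p$, and each of $a$ and $w$ is independent from $b$. Also $a\notin\acl(kw)$, since otherwise the graph of $\psi$ would be defined over $k$. So $a,b,w$ are pairwise independent but not independent, contradicting Fact~\ref{mt}(c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{franchis}(b)]
By minimality $k\langle a\rangle$ is finite over $L_0$. So the type of a tuple generating $L_0$ is minimal of order $n$ and preserves no volume form. Choose a model $Y$ of this type that is prepared for the induced map $\phi:X\dashrightarrow Y$. By~(\ref{pullback}), we have $\phi^*P_Y\leq A$ and $\phi^*K_Y\leq A$. For a small ample $H$ on $Y$ it follows that
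$$\tau(P_Y+H)\leq\tau(2A)\leq2A^n.$$
Let $\ell$ be given by $(*)$ for $n$ and $C=2A^n$. Then
$$\ell^{-n}\deg\phi\leq\vol\big(\phi^*(K_Y+\ell P_Y)\big)\leq(\ell+1)^nA^n,$$
so we may take $N=\ell^n(\ell+1)^nA^n$.

The group of differential automorphisms of $k\langle a\rangle$ over $k$ is finite by part (a), and we bound its order by taking $L_0$ to be its fixed field. Finally, suppose that the set of realisations of $p$ in $\acl(ka)$ is finite. Its code generates a differential field $L_0$ with $k\subsetneq L_0\subseteq k\langle a\rangle$, over which all its elements are conjugate to $a$. So it has at most $N$ elements.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{poly}]
Let $F$ be the given extension. Choose a differentially closed $k\supseteq k_0$ that is independent from $F$ over $k_0$, and let $p$ be the generic type of the system over $k$. The solutions in $F$ that are not algebraic over $k_0$ realise $p$. By Corollary~\ref{franchis}(a) it suffices to show that $p$ preserves no volume form.

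Otherwise there are $r\geq1$ and a nonzero $g\in k(x_1,\dots,x_n)$ with $\delta g/g=-r\sum_i\partial f_i/\partial x_i$. The right-hand side is a nonconstant polynomial. So $g\notin k$, and each irreducible factor of the numerator or denominator of $g$ divides its own derivative. Such a factor defines an invariant hypersurface. As $n\geq2$, its sharp points form an infinite and coinfinite definable set of solutions, contradicting strong minimality.
\end{proof}

\begin{remark}\label{painleve}
Trivial minimal types need not be of general type. The first Painlev\'e equation $y''=6y^2+t$ is strongly minimal and trivial; see~\cite{NP}. On Okamoto's compactified space of initial conditions $X$, the derivation is regular outside the support of a nonzero effective anticanonical divisor, which has degree zero on each of its own components~\cite{Ok}. So $-K_X$ is nef and $(K_X+\ell P_X)\cdot K_X=0$, whence $\vol(K_X+\ell P_X)=0$ for every $\ell$. In accordance with Theorem~\ref{main}, the equation preserves the form $dy\wedge dy'$.
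\end{remark}

\begin{thebibliography}{99}

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem{Bu1} A. Buium, \emph{Differential function fields and moduli of algebraic varieties}, Lecture Notes in Math. 1226, Springer, 1986.

\bibitem{Bu2} A. Buium, \emph{Differential algebraic groups of finite dimension}, Lecture Notes in Math. 1506, Springer, 1992.

\bibitem{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem{CaoP} J. Cao and M. P\u aun, \emph{Jet estimates and canonical non-vanishing: a survey}, arXiv:2612.21064.

\bibitem{CFN} G. Casale, J. Freitag and J. Nagloo, \emph{Ax--Lindemann--Weierstrass with derivatives and the genus $0$ Fuchsian groups}, Ann. of Math. 192 (2020).

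\bibitem{CHM} Z. Chatzidakis, M. Harrison-Trainor and R. Moosa, \emph{Differential-algebraic jet spaces preserve internality to the constants}, J. Symb. Log. 80 (2015).

\bibitem{CF} M. Corr\^ea and T. Fassarella, \emph{On the order of the automorphism group of foliations}, Math. Nachr. 287 (2014).

\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye and M. Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J. Math. 131 (2009).

\bibitem{FLLN} J. Freitag, O. Le\'on S\'anchez, W. Li and J. Nagloo, \emph{On the number of independent solutions of algebraic differential equations}, with an appendix by M. F. Singer, arXiv:2603.12387.

\bibitem{FM} J. Freitag and R. Moosa, \emph{Finiteness theorems on hypersurfaces in partial differential-algebraic geometry}, Adv. Math. 314 (2017).

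\bibitem{FS} J. Freitag and T. Scanlon, \emph{Strong minimality and the $j$-function}, J. Eur. Math. Soc. 20 (2018).

\bibitem{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem{HI} E. Hrushovski and M. Itai, \emph{On model complete differential fields}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{HS} E. Hrushovski and \v Z. Sokolovi\'c, \emph{Minimal subsets of differentially closed fields}, unpublished manuscript.

\bibitem{Kolchin} E. R. Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{NP} J. Nagloo and A. Pillay, \emph{On algebraic relations between solutions of a generic Painlev\'e equation}, J. Reine Angew. Math. 726 (2017).

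\bibitem{Ok} K. Okamoto, \emph{Sur les feuilletages associ\'es aux \'equations du second ordre \`a points critiques fixes de P. Painlev\'e}, Japan. J. Math. 5 (1979).

\bibitem{PS} J. V. Pereira and R. Svaldi, \emph{Effective algebraic integration in bounded genus}, Algebr. Geom. 6 (2019).

\bibitem{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).

\bibitem{PZ} A. Pillay and M. Ziegler, \emph{Jet spaces of varieties over differential and difference fields}, Selecta Math. 9 (2003).

\bibitem{SS} C. Spicer and R. Svaldi, \emph{Effective generation for foliated surfaces: results and applications}, J. Reine Angew. Math. 795 (2023).

\end{thebibliography}

\end{document}
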